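\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\def\CM{\mathbb{C}}\def\ZM{\mathbb{Z}}\def\QM{\mathbb{Q}}
\def\RM{\mathbb{R}}\def\PM{\mathbb{P}}
\def\FC{\mathcal{F}}\def\HC{\mathcal{H}}\def\OC{\mathcal{O}}
\def\Hb{\mathbf{H}}\def\qb{\mathbf{q}}\def\eb{\mathbf{e}}
\def\pG{\mathfrak{p}}\def\mG{\mathfrak{m}}
\def\reg{\mathrm{reg}}\def\e{\varepsilon}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Asymptotic aspects of Calogero--Moser families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, by one argument for all complex reflection groups and all
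parameters, Martino's conjecture that Calogero--Moser families are unions of
Rouquier families. The proof applies the maximum principle to the growth rates
of solutions of the Knizhnik--Zamolodchikov equation. A short calculation by
hand then gives the Gordon--Martino conjecture in types $H_3$, $H_4$ and $F_4$.
This contains a theorem which Bonnaf\'e and Thiel obtained by computer.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a complex reflection group on a vector space $V$, and let $c$ be a
conjugation-invariant function on its reflections. Two algebras attached to
these data divide $\Irr(W)$ into families. The blocks of the restricted
rational Cherednik algebra give the \emph{Calogero--Moser families} \cite{Gor}.
The blocks of the Hecke algebra, over a ring in which no prime number is
inverted, give the \emph{Rouquier families} \cite{BrKi}. Martino \cite{Mar1}
conjectured that the former are unions of the latter. For Coxeter groups,
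Gordon and Martino \cite{GoMa} conjectured that the Calogero--Moser families
are those of Lusztig.

\subsection{Results}
The main application to representation theory in the work of Bonnaf\'e and
Thiel is \cite[Theo.~5.15]{BoTh}: for all parameters, the first conjecture
holds for $G_4,\dots,G_{15}$ and $G_{23},\dots,G_{28}$, and the second holds
for $H_3$ and $F_4$. We prove the following statement, which contains it. The
notation is recalled in Section~\ref{sec:setup}.

\begin{theo}\label{theo:main}\hfill
\begin{itemize}
\item[(1)] For every complex reflection group and every parameter $c$, each
Calogero--Moser $c$-family is a union of Rouquier $k^\sharp$-families.
\item[(2)] If $W$ has type $H_3$, $H_4$ or $F_4$ and $c$ is real, then the
Calogero--Moser $c$-families are the Lusztig $c$-families.
\end{itemize}
\end{theo}

The proof in \cite{BoTh} treats one group at a time. It computes generators of
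the center of the Cherednik algebra (for $F_4$, one of them has 569,936 terms),
deduces the families on each relevant hyperplane of parameters, and compares
them with Chlouveraki's tables of Rouquier families.

Our proof of (1) computes neither partition. It has two steps. Characters on
which the Gaudin operators share an eigenvalue lie in one Calogero--Moser family
(Section~\ref{sec:gaudin}). A congruence between representations of the Hecke
algebra forces such a shared eigenvalue (Section~\ref{sec:martino}). The second
step is a general property of Fuchsian systems, proved in the Appendix. For
(2), it remains to separate eight pairs of characters of $F_4$
(Section~\ref{sec:f4}).

\subsection{Earlier work}
For the infinite series, Martino's conjecture was established by comparing
combinatorial descriptions of the two partitions \cite{GoMa,Mar1,Bel,Mar2}.
Exceptional groups were studied in \cite{Thi1,Thi2,BoTh}, and \cite{Thi1} shows
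that the partitions can differ. We know of no earlier uniform proof.

The use of Gaudin operators is due to Bonnaf\'e and Rouquier \cite{BoRo}, as is
the first half of Proposition~\ref{prop:linked}. Shift operators go back to
Opdam \cite{Opd}; we construct them from the monodromy as Etingof and Varchenko
do \cite[Theo.~4.1]{EtVa}. Lemmas~\ref{lem:perron} and~\ref{lem:riccati} are
versions of the Poincar\'e--Perron theorem and of the classical WKB estimate.
The Appendix is also guided by the interpretation of growth filtrations as
harmonic maps to buildings \cite{KNPS} and by abelianization along spectral
networks \cite{GMN}, though it uses no result from these two papers.

\section{Cherednik algebras and Hecke algebras}\label{sec:setup}

This section fixes the notation, which is that of \cite{BoTh}, and lists the
results quoted in the proof of Theorem~\ref{theo:main}(1).

\subsection{Parameters and Gaudin operators}
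Let $\e=\det$. A reflecting hyperplane $H=\ker\alpha_H$ has a cyclic pointwise
stabilizer $W_H$ of order $e_H$, with idempotents
$\e_{H,j}=e_H^{-1}\sum_{w\in W_H}\e(w)^jw$. Let $V^\reg$ be the complement of
these hyperplanes. The parameter $c$ corresponds to a $W$-invariant family
$k=(k_{H,j})_{j\in\ZM/e_H}$ with $\sum_jk_{H,j}=0$, through
$$A_H:=\sum_{s\in W_H\setminus\{1\}}\e(s)c_s\,s=e_H\sum_jk_{H,j}\,\e_{H,j}.$$
We put $k^\sharp_{H,j}=k_{H,-j}$ and
$$\theta=\sum_HA_H\frac{d\alpha_H}{\alpha_H}.$$
The values $\theta_v(y)\in\CM W$ of this form, for $v\in V^\reg$ and $y\in V$,
are the \emph{Gaudin operators}. For fixed $v$ they commute. For
$\chi\in\Irr(W)$, let $E_\chi$ be a representation with character $\chi$.

\subsection{Calogero--Moser families}
Let $\Hb_{t,c}$ be the rational Cherednik algebra and let $\Hb_c=\Hb_{0,c}$.
Their Verma modules are $\Delta(\chi)=\CM[V]\otimes E_\chi$.
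\begin{itemize}
\item[(C1)] A central element of $\Hb_c$ of degree $0$ acts on $\Delta(\chi)$ by
a scalar. Two characters give the same scalars if and only if their baby Verma
modules lie in one block of the restricted algebra $\overline{\Hb}_c$. This
defines the Calogero--Moser families \cite{Gor}.
\item[(C2)] The localization of $\Hb_c$ to $V^\reg$ is
$\CM[V^\reg\times V^*]\rtimes W$. The linear function $y\in V$ on $V^*$ acts on
the localization of $\Delta(\chi)$ by $\theta(y)$
\cite[Prop.~4.11]{EtGi}, \cite[\S8.3.B]{BoRo}.
\item[(C3)] Over the field $\CM(t)$, every object of category $\OC$ for
$\Hb_{t,c}$ is a direct sum of Verma modules \cite{GGOR}. (Indeed, their lowest
weights do not differ by non-zero integer multiples of $t$.)
\end{itemize}

\subsection{Rouquier families}
Let $K$ be the character field of $W$, let $\ZM_K$ be its ring of integers, and
let $N$ be the number of its roots of unity. Let $\Xi$ be a subgroup of $\CM$
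containing all $k_{H,j}/N$, with group ring $\ZM_K[\qb^\Xi]$. The Hecke algebra
$\HC$ with parameter $k^\sharp$ is the quotient of the algebra of the braid
group $\pi_1(V^\reg/W)$ over this ring by the relations
$$\prod_j\bigl(\mathbf{s}_H-e^{2\pi ij/e_H}\,\qb^{k_{H,-j}}\bigr)=0$$
on the braid reflections.
\begin{itemize}
\item[(H1)] The algebra $\HC$ is free of rank $|W|$. Over the fraction field it
is split semisimple, and $\qb^a\mapsto1$ identifies its irreducible characters
with $\Irr(W)$. See \cite{Mal} and the references in \cite[\S5]{Bon2}.
\item[(H2)] A specialization of $\HC$ to a field of characteristic $0$ is
semisimple if the image of $\qb^\Xi$ is torsion-free \cite[Theo.~3.5]{Rou}.
\item[(H3)] For $h\in\CM$, the monodromy of the $W$-equivariant system
$df=h\theta f$, with values in $E_\chi$, factors through the specialization
$\qb^a\mapsto e^{-2\pi iha}$ of $\HC$ \cite[\S4]{BMR}.
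\end{itemize}
The parameter $k^\sharp$ appears in (H3) because $A_H$ acts by $e_Hk_{H,-j}$
where $W_H$ acts by $\e^j$. The character of this monodromy is the one labelled
by $\chi$: decompose it over the field of meromorphic functions of $h$, and put
$h=0$.

For $\FC\subset\Irr(W)$, let $e_\FC$ be the corresponding central idempotent of
$\HC$ over the fraction field. By definition, $\FC$ is a union of Rouquier
$k^\sharp$-families when the coordinates of $e_\FC$ in a basis of $\HC$ lie in
$\ZM_K[\qb^\CM][(1-\qb^a)^{-1}:a\ne0]$. Note that (H1), which was established
case by case, is already needed for this definition.

\section{Families via Gaudin operators}\label{sec:gaudin}

We call $\chi,\psi\in\Irr(W)$ \emph{linked} if $\theta_v(y)$ has a common
eigenvalue on $E_\chi$ and $E_\psi$ for all $v$ and $y$. This means that a
resultant vanishes identically, so it is a Zariski closed condition on $k$.
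Since $V$ is not a finite union of hyperplanes, linked characters have a common
joint eigenvalue $\xi\in V^*$ for each $v$.

\begin{prop}\label{prop:linked}
The Calogero--Moser families are the classes of the equivalence relation
generated by linkage.
\end{prop}

\begin{proof}
By (C2), a central element of degree $0$ is a function on $V^\reg\times V^*$.
Its scalar on $\Delta(\chi)$ is its value at $(v,\xi)$, for any joint eigenvalue
$\xi$ of $\theta_v$ on $E_\chi$. So linked characters lie in one family.

Conversely, let $\FC$ be a class. Let $\mG$ be the augmentation ideal of
$\CM[V^*]^W$ and let $M=\Hb_{t,c}/\Hb_{t,c}\mG$, over the ring $\CM[t]_{(t)}$.
By (C3), $M[t^{-1}]$ is a sum of Verma modules. Let $p$ be the projection onto
those labelled by $\FC$. For an $\Hb_{t,c}$-module $M'$, write
$\widetilde{M'}=\CM(V)\otimes_{\CM[V]}M'/tM'$. By the Brauer--Nesbitt argument,
commensurable lattices give the same composition factors after this operation.
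A composition factor common to $\widetilde{pM}$ and $\widetilde{(1-p)M}$ would
therefore link a character in $\FC$ to one outside $\FC$. So there is none.

Let $m\ge0$ be minimal with $t^mpM\subset M$. If $m>0$, then $t^mp$ and
$-t^m(1-p)$ induce the same non-zero endomorphism of $\widetilde M$. It factors
through both $\widetilde{pM}$ and $\widetilde{(1-p)M}$, which is impossible.
Hence $p$ splits the algebra $M/tM=\Hb_c/\mG\Hb_c$ into left ideals
$B_1\oplus B_2$. Any morphism from $B_2$ to $B_1$, or to $\Delta(\chi)$ with
$\chi\in\FC$, vanishes over $\CM(V)$, and so vanishes because its target is
torsion-free. The same holds with the roles exchanged. Thus $B_1$ and $B_2$ are
two-sided ideals, $B_2$ kills the Verma modules labelled by $\FC$, and $B_1$
kills the others. As $\overline{\Hb}_c$ is a quotient of $B_1\times B_2$, the
set $\FC$ is a union of families.
\end{proof}

\section{The Martino conjecture}\label{sec:martino}

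\subsection{Shift operators}
Let $R$ be the ring of rational functions of $h$ which are regular on
$\PM^1\setminus\QM$, including at $h=\infty$. A \emph{shift operator} for a
matrix-valued form $\theta$ on a variety $X$ is an invertible matrix $S$ over
$R\otimes\CM[X]$ such that
\begin{equation}\label{eq:shift}
dS=(h+1)\,\theta S-h\,S\theta .
\end{equation}
It sends solutions of $df=h\theta f$ to solutions of $df=(h+1)\theta f$.

In this subsection and the next we assume that all $k_{H,j}$ lie in $N\ZM$, and
we take $\Xi=\ZM$. Restrict $\theta$, acting on $E_\chi$, to a generic line
$z\mapsto v+zy$. Its residues are the $A_H$ and, at infinity, the scalar
$-\sum A_H$, which is both rational and an algebraic integer. So all residues
are semisimple with integer eigenvalues, as the Appendix requires.

\begin{lem}\label{lem:shift}
The form $\theta$ on $V^\reg$, acting on $E_\chi$, has a shift operator.
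\end{lem}

\begin{proof}
If $e^{2\pi ih}$ is transcendental, the monodromies at $h$ and $h+1$ are
isomorphic by (H1) and (H3). So \eqref{eq:shift} has a non-zero $W$-equivariant
solution, which is algebraic because the singularities are regular. There are
uncountably many such $h$, so one finite-dimensional space of matrices contains
solutions for infinitely many of them. Hence there is a non-zero equivariant
solution $S$ over $\CM(h)$. Scale it so that its coefficients lie in $R$ and have
no common zero on $\PM^1\setminus\QM$.

Fix $h\in\PM^1\setminus\QM$, let $j>0$ be the generic rank of $S(h)$, and
restrict to a generic line. At a singular point $a$, put
$n_a=\sum_\lambda\lambda\operatorname{rank}S_\lambda(h)$, in the notation of
Lemma~\ref{lem:local}. By that lemma, $\bigwedge^jS(h)$ has order at least $n_a$
at $a$, and the residue of $\theta$ has trace $n_a$ on the subbundle spanned by
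the image of $S(h)$. This subbundle is stable under $\tau d-\theta$, where
$\tau=1/(h+1)$ is zero or irrational. The residue theorem, applied to its
determinant, gives $\sum n_a\in\tau\ZM$. Hence $\sum n_a=0$, and
$\prod_{a\ne\infty}(z-a)^{-n_a}\bigwedge^jS(h)$ is constant.

The image of $S(h)$ is thus constant along generic lines, and so generically
constant on $V^\reg$. It is $W$-stable, so it equals $E_\chi$. Finally
$d\log\det S=\tr\theta$, so $\det S=\mu(h)\prod\alpha_H^{\tr A_H}$ with
$\mu\in R$. We have just shown that $\mu$ is a unit.
\end{proof}

\subsection{Integral parameters}
For a maximal ideal $\pG$ of $\ZM_K$, let $\val_\pG$ be the Gauss valuation: on a
Laurent polynomial, it is the least $\pG$-adic valuation of a coefficient.

\begin{prop}\label{prop:integral}
If no character in $\FC$ is linked to one outside $\FC$, then $\val_\pG\ge0$ on
the coordinates of $e_\FC$.
\end{prop}

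\begin{proof}
Embed $K(\qb)$ in $\CM$ by sending $\qb$ to a transcendental number
$e^{-2\pi ih_0}$. Extend $\val_\pG$ to a real-valued valuation of $\CM$, with
ring $\Lambda$; a bar denotes reduction modulo its maximal ideal. Then $\qb$ and
all $\qb-\zeta$, for $\zeta$ a root of unity, are units of $\Lambda$.

Suppose that $e=e_\FC\notin\Lambda\HC$. Choose a non-unit $\varpi\in\Lambda$ such
that $\varpi e$ lies in $\Lambda\HC$ and has non-zero reduction. Put
$$M_1=\Lambda\HC e,\qquad M_2=\{x\in\Lambda\HC: xe=0\}.$$
The rule $xe\mapsto\varpi x(1-e)$ gives a non-zero morphism of $\HC$-modules
$\overline{M_1}\to\overline{M_2}$. It is well defined because
$\varpi x(1-e)\in\varpi M_2$ when $xe=0$.

Let $\CM W=E_1\oplus E_2$ be the decomposition given by $\FC$ and its complement.
By (H3), $\Hom_\Lambda(M_1,M_2)$ is a monodromy-stable lattice of solutions of
$df=h_0\theta f$ with values in $\Hom(E_1,E_2)$. We have found a non-zero
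invariant in its reduction. This system has the shift operator
$f\mapsto S_2fS_1^{-1}$, where $S_1$ and $S_2$ come from Lemma~\ref{lem:shift}.
Theorem~\ref{theo:fuchs}, applied on generic lines, shows that
$\det\theta_v(y)$ vanishes identically on $\Hom(E_1,E_2)$. This determinant is a
product of the resultants attached to pairs $\chi\in\FC$, $\psi\notin\FC$. So one
such pair is linked, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}(1)}
Let $k$ be arbitrary, let $\FC$ be a Calogero--Moser family, and take $\Xi$
finitely generated. Write the coordinates of $e_\FC$ as quotients of elements of
$\ZM_K[\qb^\Xi]$. This ring is normal and noetherian. It therefore suffices to
show that $e_\FC$ has no pole at a prime of height one which contains no
$1-\qb^a$ with $a\ne0$.

If the residue field has characteristic $0$, the reduction of $\HC$ is semisimple
by (H2). The localization of $\HC$ is then a separable algebra, so it contains
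$e_\FC$.

Otherwise the valuation of the prime is some $\val_\pG$. Consider two conditions
on $\varphi\in\Hom(\Xi,\CM)$: that $\varphi$ be injective on the finitely many
exponents in our quotients, and that no character in $\FC$ be linked to one
outside $\FC$ for the parameter $\varphi(k)$. Both are Zariski open, and both hold
for the inclusion $\Xi\subset\CM$ by Proposition~\ref{prop:linked}. So both hold
for some $\varphi\in\Hom(\Xi,\ZM)$. The specialization
$\qb^a\mapsto\qb^{\varphi(a)}$ preserves the valuations of the coordinates of
$e_\FC$, and sends $e_\FC$ to the idempotent of $\FC$ for $\varphi(k)$.
Proposition~\ref{prop:integral} concludes the proof.\qed

\section{The Gordon--Martino conjecture for $H_3$, $H_4$ and $F_4$}\label{sec:f4}

\subsection{Parabolic subgroups}
For a parabolic subgroup $P$, put $\eb_P=\sum_{W_H\subset P}A_H$. The element
$\eb_W=\theta_v(v)$ is central, and its scalar is constant on Calogero--Moser
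families.

\begin{lem}\label{lem:mean}
Let $\chi$ and $\psi$ be linked. There are numbers $n_H$, constant on $W$-orbits,
such that for every parabolic subgroup $P$ the sum $n_P=\sum_{W_H\subset P}n_H$ is
a mean of common eigenvalues of $\eb_P$ on $E_\chi$ and $E_\psi$. In particular,
such eigenvalues exist.
\end{lem}

\begin{proof}
Let $\xi$ be the mean of the common joint eigenvalues of $\theta$ over an
algebraic closure of $\CM(V)$. It is a rational $1$-form, invariant under $W$ and
under homotheties. It is locally bounded, hence regular, on $V^\reg$. If $v$ has
stabilizer $P$ and $y$ is generic, then $z\,\theta_{v+zy}(y)\to\eb_P$ as $z\to0$.
So $z\,\xi_{v+zy}(y)$ tends to one of finitely many means of common eigenvalues of
$\eb_P$. For $P=W_H$, this shows that $\xi$ has a logarithmic pole along $H$ with
constant residue $n_H$. By homogeneity $\xi=\sum n_H\,d\alpha_H/\alpha_H$, so the
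limit for general $P$ is $n_P$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}(2)}
Like \cite{BoTh}, we use the known Lusztig families and their equality with the
Rouquier families \cite{Chl}. By part (1), it is enough to find as many
Calogero--Moser families as there are Lusztig families. For $c=0$ there is only
one Lusztig family, so let $c\ne0$.

Types $H_3$ and $H_4$ have $7$ and $13$ Lusztig families \cite{GePf}. The sum of
the reflections acts on their irreducible representations by
$0,\pm3,\pm5,\pm15$ and by $0,\pm10,\pm12,\pm15,\pm20,\pm30,\pm60$ respectively.
This settles both types.

Let $W=\langle s_1,s_2,t_1,t_2\rangle$ have type $F_4$, with $s_2t_1$ of order
$4$, and put $a=c_{s_i}$, $b=c_{t_i}$. Using linear characters and the diagram
automorphism, we may assume that $0\le a\le b$. For $a>0$ there are $11$ Lusztig
families if $b=a$, $15$ if $b=2a$, and $21$ otherwise
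\cite[\S22.27]{Lus}, \cite{Gec}. For $a=0$ there are $7$, induced from the
triality orbits of families of the normal subgroup of type $D_4$ (see \cite{Bon1}
for zero parameters).

Write $d_{x,y}$ for a character $\chi$ of degree $d$ with $x=6\chi(s_1)/d$ and
$y=6\chi(t_1)/d$. Five characters have $x=y=0$. The other twenty are
$$1_{\pm6,\pm6},\quad 2_{\pm6,0},\quad 2_{0,\pm6},\quad 4_{\pm3,\pm3},\quad
8_{\pm3,0},\quad 8_{0,\pm3},\quad 9_{\pm2,\pm2}.$$
The element $-\eb_W$ acts by $2(ax+by)$. For $a=0$ this takes $7$ values, as
required. Otherwise, normalize $a=1$. We then get $9$ values for $b=1$, $13$ for
$b=2$, $17$ for $b=3$, $19$ for $b\in\{\frac32,\frac52,4,5\}$, and $21$ for all
other $b$. Each of the eight pairs in Table~\ref{table:pairs} is a level set of
$\eb_W$, and so is its twist by $\e$. Twisting by $\e$ preserves linkage. By
Proposition~\ref{prop:linked}, we reach the required numbers once we know that
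these eight pairs are not linked.

Let $P=\langle s_1,s_2,t_1\rangle$ and $P'=\langle s_2,t_1,t_2\rangle$. The
character $2_{6,0}$ factors through the quotient $\langle t_1,t_2\rangle$, and
$4_{3,3}=V$, $8_{3,0}=V\otimes2_{6,0}$, $9_{2,2}=\mathrm{S}^2V-1$. Restricting to
$P$ and $P'$, we find the following eigenvalues.
$$\begin{array}{c|l|l}
 & -\eb_P & -\eb_{P'}\\ \hline
1_{6,6} & 6a+3b & 6b+3a\\
2_{6,0} & 6a\pm3b & 3a\\
4_{3,3} & 6a+3b,\ 2a+b & 6b+3a,\ 2b+a\\
8_{3,0} & 6a\pm3b,\ 2a\pm b & 3a,\ a\pm2b\\
9_{2,2} & 6a+3b,\ 3b,\ 2a\pm b & 6b+3a,\ 3a,\ 2b\pm a
\end{array}$$
For $d_{-x,y}$, replace $a$ by $-a$. For $d_{y,x}$, exchange $a$ with $b$ and $P$
with $P'$. This gives Table~\ref{table:pairs}.

\begin{table}[htbp]
$$\renewcommand{\arraystretch}{1.15}
\begin{array}{c|l|c|l|l}
b & \chi,\ \psi & \text{element} & \text{on }E_\chi & \text{on }E_\psi\\ \hline
3/2 & 1_{-6,6},\ 8_{3,0} & -\eb_{P'} & 6 & 4,3,-2\\
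5/2 & 9_{-2,2},\ 8_{3,0} & -\eb_P & \frac{15}2,\frac32,\frac12,-\frac92
    & \frac{27}2,\frac92,-\frac12,-\frac32\\
3 & 1_{-6,6},\ 4_{3,3} & -\eb_P & 3 & 15,5\\
3 & 4_{-3,3},\ 2_{6,0} & -\eb_P & 3,1 & 15,-3\\
4 & 9_{-2,2},\ 2_{6,0} & -\eb_{P'} & 21,9,7,-3 & 3\\
5 & 4_{-3,3},\ 9_{2,2} & -\eb_P & 9,3 & 21,15,7,-3\\ \hline
1 & 8_{3,0},\ 8_{0,3} & -\eb_P & 9,3,1 & 3,-1\\
  & & -\eb_{P'} & 3,-1 & 9,3,1\\
2 & 4_{-3,3},\ 8_{3,0} & -\eb_P & 0 & 12,4,0\\
  & & -\eb_{P'} & 9,3 & 5,3,-3
\end{array}$$
\caption{Eigenvalues for the eight pairs in type $F_4$, with $a=1$.}
\label{table:pairs}
\end{table}

The first six pairs have no common eigenvalue, so they are not linked by
Lemma~\ref{lem:mean}. The groups $P$, $P'$ and $W$ contain $6+3$, $3+6$ and
$12+12$ reflections of the two classes, so that $n_P+n_{P'}=\frac34n_W$. If one of
the last two pairs were linked, we would have $n_W=-6$, while $n_P+n_{P'}$ would be
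$-6$ or $-3$. This is impossible.\qed

\appendix
\renewcommand\thesection{\Roman{section}}

\section{Fuchsian systems with a shift operator}

\noindent\textbf{Hypothesis and notation.}
\emph{We fix a complex vector space $E$ of dimension $d\ge1$ and a form
$\theta=\sum_aA_a\,dz/(z-a)$ with values in $\mathrm{End}(E)$. Its residues,
including the one at infinity, are semisimple with integer eigenvalues. The
points $a$ and $\infty$ are called singular, and $X$ is their complement in
$\PM^1$. We fix a valuation $\val:\CM^\times\to\RM$ with ring $\Lambda$, and a
number $h_0$ such that $q=e^{2\pi ih_0}$ and all $q-\zeta$, for $\zeta$ a root of
unity, are units of $\Lambda$. In particular $h_0\notin\QM$.}

\begin{theo}\label{theo:fuchs}
Assume that $\theta$ has a shift operator $S$. Let $L$ be the local system of
solutions of $df=h_0\theta f$, and let $\Gamma\subset L$ be a local system of free
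$\Lambda$-modules of rank $d$. If the reduction $\overline\Gamma$ has a non-zero
global section, then $\det\theta$ vanishes identically.
\end{theo}

We filter $L$ by growth under repeated shifts. The maximum principle is then used
twice: first to show that these filtrations reduce well, and then to show that the
global section has constant growth rate.

\subsection{Local structure}
At a singular point, let $x=z-a$ or $x=1/z$ and write $\theta=A(x)\,dx/x$. Let
$E=\bigoplus_{\lambda\in\ZM}E_\lambda$ be the eigenspace decomposition of $A(0)$.

\begin{lem}\label{lem:local}
Every solution of \eqref{eq:shift} over $R((x))$ has the form
$$S=g(h+1)\Bigl(\bigoplus_\lambda x^\lambda S_\lambda\Bigr)g(h)^{-1},$$
where $g$ and the endomorphisms $S_\lambda$ of $E_\lambda$ have entries in
$R[[x]]$, and $g\equiv1\bmod x$. If $S$ is invertible, then each $S_\lambda$ is
invertible over $R[[x]]$.
\end{lem}

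\begin{proof}
Solve $h^{-1}xg'=Ag-g\tilde A$ order by order, with $\tilde A$ block diagonal. At
order $m$ one only divides by $m/h-\lambda+\lambda'$ with $\lambda\ne\lambda'$,
which is a unit of $R$. If the $(\lambda,\lambda')$ block of $g(h+1)^{-1}Sg(h)$ is
non-zero, the leading term of \eqref{eq:shift} shows that its order is
$(h+1)\lambda-h\lambda'$. So $\lambda=\lambda'$ and the order is $\lambda$. The
same argument applies to $S^{-1}$.
\end{proof}

From now on $S$ is a shift operator. Expand it as $S=\Phi+\Psi/h+\cdots$. Then
$\Phi$ is invertible on $X$, commutes with $\theta$, and satisfies
$d\Phi=\theta\Phi+[\theta,\Psi]$. Let $E=E'\oplus E''$ be a local holomorphic
decomposition stable under $\theta$ and $\Phi$. Multiply the last equation by
$\Phi^{-1}$ and by the projection onto $E'$, and take traces. This gives
\begin{equation}\label{eq:dlog}
d\log\det(\Phi|E')=\tr(\theta|E').
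\end{equation}
Apply this to the joint generalized eigenspaces at a generic point: on the
generalized $\phi$-eigenspace of $\Phi$, the only eigenvalue of $\theta$ is
$d\log\phi$. \emph{It therefore suffices to find an eigenvalue of $\Phi$ whose
modulus is constant on an open set.}

Near a singular point, $E_\lambda$ extends to a spectral subbundle
$E_\lambda(x)$ of $A(x)$, formally equal to $g(\infty)E_\lambda$. By
Lemma~\ref{lem:local}, $x^{-\lambda}\Phi$ is holomorphic and invertible on it. So
the eigenvalues of $\Phi$ on $E_\lambda(x)$ satisfy
\begin{equation}\label{eq:growth}
\log|\phi|=\lambda\log|x|+O(1).
\end{equation}

\subsection{Two filtrations}
Let $Y_0(z):L_z\to E$ be evaluation at $z$, and define $Y_n$ for all $n\in\ZM$ by
$Y_{n+1}=S(h_0+n)Y_n$. Thus $Y_n$ identifies $L$ with the solutions of
$df=(h_0+n)\theta f$. Unless stated otherwise, limits are taken as $n\to+\infty$.

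Let $r_1\le\dots\le r_d$ be the numbers $\log|\phi|$, for $\phi$ an eigenvalue of
$\Phi(z)$. Put $\Omega_j=\{z\in X:r_j<r_{j+1}\}$ and $\Omega_0=\Omega_d=X$. On
$\Omega_j$ we have $E=E'_j\oplus E''_j$, where $E'_j$ belongs to the $j$
eigenvalues of smallest modulus and $E''_j$ to the others.

\begin{lem}\label{lem:perron}
At each point of $\Omega_j$ there are unique subspaces $F_j$ and $F^*_j$ of $L$
with $Y_nF_j\to E'_j$ and $Y_{-n}F^*_j\to E''_j$. They are locally constant, and
the convergence is locally uniform. The $F_j$ increase with $j$ and the $F^*_j$
decrease.
\end{lem}

\begin{proof}
On a small disc, choose frames and norms such that $\Phi=\diag(\Phi_1,\Phi_2)$
with $\|\Phi_1\|<\rho_1<\rho_2<\|\Phi_2^{-1}\|^{-1}$. For large $n$, the matrix
$S(h_0+n)^{-1}$ acts on graphs of maps $Q:E'_j\to E''_j$ of norm at most $1$ by a
uniform contraction, which tends to $Q\mapsto\Phi_2^{-1}Q\Phi_1$. So there is a
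unique sequence of such graphs compatible with the shifts, and it tends uniformly
to $E'_j$. This defines $F_j$. The norm of $Y_nf$ is $O(\rho_1^n)$ for $f\in F_j$,
and is at least a positive multiple of $\rho_2^n$ otherwise. Hence the $F_j$ are
nested. They are locally constant because, by Gronwall's inequality, moving from
$z$ to $z'$ changes this norm by a factor at most $e^{Cn|z-z'|}$. For $F^*_j$, use
the inverse shifts.
\end{proof}

The next lemma propagates such convergence along a path.

\begin{lem}\label{lem:riccati}
Consider systems $df/dt=n\bigl(\diag(a_1(t),a_2(t))+o(1)\bigr)f$ on a real
interval, possibly infinite, with $o(1)$ uniform in $t$. Assume that the $a_i(t)$
stay close enough to constant matrices $a_i$, where every eigenvalue of $a_1$ has
larger real part than every eigenvalue of $a_2$. If spaces of solutions tend to the
first summand at the initial end of the interval, then they do so uniformly on the
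interval.
\end{lem}

\begin{proof}
Write the spaces as graphs of maps $Q$. While $\|Q\|\le1$, we have
$dQ/dt=n(a_2(t)Q-Qa_1(t)+o(1))$. The eigenvalues of $Q\mapsto a_2Q-Qa_1$ have
negative real part. For a suitable Hermitian norm and some $\eta>0$, it follows that
$d\|Q\|/dt\le n(-\eta\|Q\|+o(1))$.
\end{proof}

\subsection{A determinant}
Consider the group of germs at infinity of sequences in $\CM^\times$. Since $\RM$ is
divisible, there is a homomorphism from this group to $\RM$ which sends every
sequence converging in $\CM^\times$ to the valuation of its limit. We fix one, and
denote it also by $\val$.

Let $E=E'\oplus E''$ be as in \eqref{eq:dlog} along a path. Let $F$ and $F^*$ be
locally constant subspaces of $L$ such that $Y_nF\to E'$ and $Y_{-n}F^*\to E''$
uniformly on the path. Let $\omega$, $\omega^*$ and $\omega_0$ generate the top
exterior powers of the free $\Lambda$-modules $F\cap\Gamma$, $F^*\cap\Gamma$ and
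$\Gamma$. We set
$$\delta_n=\det(\Phi|E')^{-2n}\;
\frac{Y_n\omega\wedge Y_{-n}\omega^*}{Y_{-n}\omega_0},
\qquad \gamma(F,F^*)=\val\bigl((\delta_n)_n\bigr).$$
The number $\gamma(F,F^*)$ does not depend on the generators.

\begin{lem}\label{lem:transport}
The number $\gamma(F,F^*)$ is constant along the path.
\end{lem}

\begin{proof}
In a local frame of determinant $1$ adapted to $E'\oplus E''$, the system becomes
$df=(h\diag(\theta_1,\theta_2)+B)f$, where $B$ is independent of $h$ and $\tr B=0$.
Bases of $F$ and $F^*$ give solution matrices $\binom{U}{QU}$ at $h_0+n$ and
$\binom{Q^*U^*}{U^*}$ at $h_0-n$, with $Q,Q^*\to0$. We have
\begin{align*}
d\log\det U&=(h_0+n)\tr\theta_1+\tr B_{11}+\tr(B_{12}Q),\\
d\log\det U^*&=(h_0-n)\tr\theta_2+\tr B_{22}+\tr(B_{21}Q^*).
\end{align*}
The numerator of $\delta_n$ is $\det U\det U^*\det(1-QQ^*)$, and its denominator
has logarithmic derivative $(h_0-n)\tr\theta$. By \eqref{eq:dlog},
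$$d\log\frac{\delta_n}{\det(1-QQ^*)}=\tr(B_{12}Q)+\tr(B_{21}Q^*)\longrightarrow0.$$
So the ratio of the values of $\delta_n$ at two points tends to $1$.
\end{proof}

In particular, $\gamma_j=\gamma(F_j,F^*_j)$ is locally constant on $\Omega_j$. It is
bounded, because the semialgebraic set $\Omega_j$ has finitely many components.

Near a singular point, write $L=\bigoplus L_\lambda$, where the local monodromy acts
on $L_\lambda$ by $q^\lambda$. The differences of these eigenvalues are units, so
$\Gamma$ is the direct sum of the $L_\lambda\cap\Gamma$.

\begin{lem}\label{lem:puncture}
Let $\kappa\in\ZM$ and $j=\sum_{\lambda\ge\kappa}\dim E_\lambda$. Near the singular
point, $F_j=\bigoplus_{\lambda\ge\kappa}L_\lambda$ and $\gamma_j=0$. In particular,
$\gamma_0=\gamma_d=0$ on $X$.
\end{lem}

\begin{proof}
By \eqref{eq:growth}, a punctured disc lies in $\Omega_j$, and there
$E'_j=\bigoplus_{\lambda\ge\kappa}E_\lambda(x)$. Put
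$F=\bigoplus_{\lambda\ge\kappa}L_\lambda$ and
$F^*=\bigoplus_{\lambda<\kappa}L_\lambda$. The systems are non-resonant because
$h_0\notin\QM$. So there are isomorphisms $T_n:L_\lambda\to E_\lambda$ such that
$$Y_nf=x^{(h_0+n)\lambda}\bigl(T_nf+O(x)\bigr)\qquad(f\in L_\lambda).$$
Thus $Y_nF$ and $Y_{-n}F^*$ agree with $E'_j$ and $E''_j$ at $x=0$.
Lemma~\ref{lem:riccati}, with $t=\log|x|$, gives uniform convergence on a short
radius. Hence $F=F_j$ and $F^*=F^*_j$.

The frame in the proof of Lemma~\ref{lem:transport} can be taken holomorphic at
$x=0$, so we may compute $\gamma_j$ there, with $\omega_0=\omega\wedge\omega^*$. By
Lemma~\ref{lem:local}, $T_{n+1}=S_\lambda(h_0+n)|_{x=0}\,T_n$ on $L_\lambda$. The
function $\mu=\prod_{\lambda\ge\kappa}\det S_\lambda|_{x=0}$ is a unit of $R$, so
$\mu(h)=\mu(\infty)\prod_i(h-a_i)/(h-a'_i)$ with $a_i,a'_i\in\QM$. Therefore
$$\delta_n|_{x=0}=\prod_{m=-n}^{n-1}\frac{\mu(h_0+m)}{\mu(\infty)}
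\longrightarrow\prod_i\frac{\sin\pi(h_0-a_i)}{\sin\pi(h_0-a'_i)}.$$
Up to a root of unity, the limit is
$\prod_i(q-e^{2\pi\sqrt{-1}a_i})/(q-e^{2\pi\sqrt{-1}a'_i})$, which is a unit of
$\Lambda$.
\end{proof}

\subsection{Crossing a wall}
The eigenvalues $\phi_1,\dots,\phi_d$ of $\Phi$ are algebraic functions. So all but
finitely many points $z_0\in X$ are \emph{ordinary}, in the following sense.
\begin{itemize}
\item The $\phi_i$ are holomorphic near $z_0$, and any two of them are identical or
differ at $z_0$.
\item Put $u_i=\log|\phi_i|$. The differences $u_i-u_{i'}$ which vanish at $z_0$, but
not identically, have non-zero differentials and one common zero curve near $z_0$.
\end{itemize}
We call this curve the \emph{wall}; if there are no such differences, any smooth curve
through $z_0$ will do. Choose a short transversal segment $z(t)$ with $z(0)=z_0$, and
let $b_i$ be the derivative of $u_i(z(t))$ at $t=0$.

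Let $r$ be one of the values $u_i(z_0)$, and let $\beta\in\RM$ be different from all
$b_i$. Put
$$\begin{aligned}
I&=\{i:u_i(z_0)<r\},&\qquad I^+&=I\cup\{i\in J\setminus I:b_i<\beta\},\\
J&=\{i:u_i(z_0)\le r\},& I^-&=I\cup\{i\in J\setminus I:b_i>\beta\}.
\end{aligned}$$
The sets $I$ and $J$ index the smallest $u_i$ near $z_0$, and $I^\pm$ does so on the
side $\pm t>0$. We label the corresponding $E'$, $E''$, $F$, $F^*$ and $\gamma$ by these
sets, and continue them across the wall. We write $\overline F$ for the image of
$F\cap\Gamma$ in $\overline\Gamma$.

\begin{lem}\label{lem:wall}
We have $\gamma_{I^+}+\gamma_{I^-}\ge\gamma_I+\gamma_J$. If equality holds, then
$\overline F_{I^+}\cap\overline F_{I^-}=\overline F_I$.
\end{lem}

\begin{proof}
The holomorphic bundles $Y_nF_I\subset Y_nF_J$ are preserved by the system, and converge
near $z_0$ together with their derivatives. In convergent frames, the induced system on
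their quotient therefore has matrix $n(\theta|_{E'_J/E'_I}+o(1))$. As we move along the
segment from $t>0$ to $0$, the eigenvalues of $\theta$ have real parts close to $-b_i$,
so the indices in $I^+\setminus I$ dominate. By Lemma~\ref{lem:riccati}, the convergence
$Y_nF_{I^+}\to E'_{I^+}$ is uniform up to $z_0$. The same argument applies to
$F^*_{I^+}$, $F_{I^-}$ and $F^*_{I^-}$. By Lemma~\ref{lem:transport}, all four numbers
$\gamma$ may be computed at $z_0$.

Choose the generators in the form $\omega_{I^\pm}=\omega_I\wedge\omega_\pm$, by extending
a basis of $F_I\cap\Gamma$. The limits $E'_{I^\pm}/E'_I$ are complementary in
$E'_J/E'_I$, so
$$\omega_I\wedge\omega_+\wedge\omega_-=\nu\,\omega_J
\qquad\text{with }0\ne\nu\in\Lambda.$$
Here $\nu$ is a unit if and only if
$\overline F_{I^+}\cap\overline F_{I^-}=\overline F_I$. Define $\nu^*\in\Lambda$ in the
same way from the spaces $F^*$.

Choose a basis of $Y_nF_I$, and extensions of it to $Y_nF_{I^\pm}$, which converge to
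bases adapted to the generalized eigenspaces of $\Phi(z_0)$. Their union is a basis of
$Y_nF_J$. Do the same for the $Y_{-n}F^*$. Comparing determinants in these bases gives
$$\frac{\delta_n(I^+)\,\delta_n(I^-)}{\delta_n(I)\,\delta_n(J)}
\longrightarrow\pm\nu\nu^*.$$
Hence $\gamma_{I^+}+\gamma_{I^-}-\gamma_I-\gamma_J=\val\nu+\val\nu^*$, and both terms
are non-negative.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:fuchs}}
Consider the function
$$G=\sum_{j=1}^{d-1}(r_{j+1}-r_j)\,\gamma_j$$
on $X$, where the $j$-th term is $0$ outside $\Omega_j$. By \eqref{eq:growth}, the only
unbounded gaps $r_{j+1}-r_j$ are those of Lemma~\ref{lem:puncture}, for which
$\gamma_j=0$. So $G$ is bounded.

Near an ordinary point, $G$ is continuous. On each side of the wall it is a linear
combination of the harmonic functions $u_i$. Since $\gamma_0=\gamma_d=0$, we can write
$G=\int_\RM\gamma_{\{i:u_i<\rho\}}\,d\rho$. Substituting $\rho=r\pm\beta t$ near each of
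the distinct values $r$ of the $u_i(z_0)$, we obtain
$$\lim_{t\to0^+}\frac{G(z(t))+G(z(-t))-2G(z_0)}{t}
=\sum_r\int_\RM(\gamma_{I^+}+\gamma_{I^-}-\gamma_I-\gamma_J)\,d\beta.$$
This jump in the derivative is non-negative by Lemma~\ref{lem:wall}. So $G$ is a bounded
subharmonic function on the complement of a finite subset of $\PM^1$, and is therefore
constant. The integrands are non-negative step functions, so they vanish. Thus, at every
ordinary point,
\begin{equation}\label{eq:meet}
\overline F_{I^+}\cap\overline F_{I^-}=\overline F_I .
\end{equation}

Now let $\sigma\ne0$ be a global section of $\overline\Gamma$, and put
$$u(z)=\min\{r_j(z):z\in\Omega_j,\ \sigma\in\overline F_j\}.$$
Near a singular point, $\sigma$ is fixed by the local monodromy, so it lies in
$\overline{L_0}$. By Lemma~\ref{lem:puncture} with $\kappa=0$ and by \eqref{eq:growth},
$u$ is bounded above.

At an ordinary point, take $r=u(z_0)$, so that
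$\sigma\in\overline F_J\setminus\overline F_I$. There are $i,i'\in J\setminus I$ such that
$u=u_i$ on the side $t>0$ and $u=u_{i'}$ on the side $t<0$. If $b_i<b_{i'}$, choose
$\beta$ between them. Then $\sigma$ lies in both $\overline F_{I^+}$ and
$\overline F_{I^-}$, contrary to \eqref{eq:meet}. Hence $b_i\ge b_{i'}$, which means that
$u=\max(u_i,u_{i'})$ near $z_0$.

So $u$ is subharmonic outside a finite set and bounded above, and it too is constant. Some
$|\phi_i|$ is then constant on an open set, and there $\theta$ has the eigenvalue
$d\log\phi_i=0$.\qed

\end{document}
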